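\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
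\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\et}{\textrm{\'et}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\co}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Bott inversion in tame cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tame cohomology, Bott element, logarithmic de Rham-Witt sheaves, motives, topological cyclic homology}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$. By theorems of Thomason and Levine, \'etale cohomology with coefficients prime to $p$ is obtained from algebraic cycles by inverting a Bott element. We prove the corresponding theorem at $p$. The \'etale topology is replaced by the tame topology, and roots of unity by $p$-power torsion points of abelian varieties. Over a finite field one such point is enough. For smooth projective varieties over $\bar\F_p$ it follows that motivic cohomology and $K$-theory modulo $p^m$ agree with logarithmic de Rham-Witt cohomology and topological cyclic homology after inverting a single logarithmic form on a single curve. Purity and homotopy invariance of tame cohomology are consequences. Resolution of singularities is not used.
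\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{\texorpdfstring{Bott inversion in the prime to $p$ case}{Bott inversion in the prime to p case}}
Let $X$ be a smooth variety over an algebraically closed field $k$ of characteristic $p$, and let $\ell\geq 5$ be a prime different from $p$. A point of order $\ell$ on $\Gm$ defines classes $\tau\in H^0(k,\Z/\ell(1))$ and $\beta\in K_2(k;\Z/\ell)$, the \emph{Bott elements}. They account for the whole difference between the Zariski and the \'etale topology.

\begin{theorem}[\cite{Tho85}, \cite{Lev00}]\label{thm:classical}
The presheaf $K(-;\Z/\ell)[\beta^{-1}]$ satisfies \'etale descent on $X$, and inverting $\tau$ in motivic cohomology gives an isomorphism
\[
\colim_N H^i(X,\Z/\ell(n+N))\cong H^i_\et(X,\mu_\ell^{\otimes n}).
\]
\end{theorem}

This was extended to categories of motives in \cite{HH05} and to motivic spectra in \cite{BEO}. Thomason used his theorem to prove absolute purity for sufficiently large $\ell$ \cite{Tho84}.

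\subsection{Zariski, \'etale and tame cohomology of the log de Rham-Witt sheaves}
From now on $k$ is a perfect field of characteristic $p$. We fix $m\geq1$, put $\Lambda=\Z/p^m$, and write $\nu(n)=W_m\Omega^n_{\log}$ for the logarithmic de Rham-Witt sheaf, which is zero for $n<0$. For smooth $X$, Geisser and Levine \cite{GL00} identified $H^i_\Zar(X,\nu(n))$ with the motivic cohomology group $H^{n+i}(X,\Lambda(n))$. These groups compute $K$-theory modulo $p^m$. By Geisser and Hesselholt \cite{GH99}, the groups $H^i_\et(X,\nu(n))$ compute topological cyclic homology in the same way.

There are two obstacles to a version of Theorem \ref{thm:classical} at $p$. The group $\Gm$ has no points of order $p$, and $K_j(k;\Lambda)=0$ for $j>0$, so the ground field offers nothing to invert. Moreover the \'etale topology is too fine.

\begin{example}
The class of $x^p-x=t$ in $H^1_\et(\mathbb{A}^1_k,\Z/p)$ is non-zero and vanishes at $t=0$. Motivic cohomology is homotopy invariant, and this property passes to colimits. Hence no form of Bott inversion can produce the \'etale cohomology of all smooth schemes.
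\end{example}

The tame topology of H\"ubner and Schmidt \cite{HS21} removes such classes. Its cohomology groups $H^i_t$ agree with \'etale cohomology on projective schemes \cite[Proposition 8.2]{HS21}. Assuming resolution of singularities, Koubaa \cite{Kou24} proved purity for $H^*_t(-,\nu(n))$. Merici \cite{Mer24} deduced homotopy invariance, and representability in the category $\DM_t(k,\Lambda)$ of tame motives. So tame cohomology has the formal properties of \'etale cohomology with invertible coefficients. These results do not say how much of it is accounted for by algebraic cycles.

\subsection{Bott inversion for tame cohomology in positive characteristic}
Unlike $\Gm$, abelian varieties can have points of order $p$. On the Jacobian of a curve $C$ they are the global sections of $\nu(1)$. Our main theorem says that such a section can serve as a Bott element.

\begin{theorem}\label{thm:main}
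For every prime power $p^m$ there are a finite field $k_0$, a smooth projective curve $C$ over $k_0$ and a form $\omega\in H^0(C,\nu(1))$ with the following property. Let $k$ be an algebraic extension of $k_0$ and let $X$ be a smooth variety over $k$. Then for all $i$ and $n$ the map
\[
\colim_N H^i_\Zar(X\times C^N,\nu(n+N))\longrightarrow \colim_N H^i_t(X\times C^N,\nu(n+N))
\]
is an isomorphism. Here the transition maps are the external products with $\omega$, and those on the right are injective.

If $p^m=2$, one can take for $C$ any ordinary elliptic curve over $\bar\F_2$, with a sufficiently large field of definition $k_0$.
\end{theorem}

\begin{remark}
In other words, every tame class comes from motivic cohomology after multiplication by a power of $\omega$, and a motivic class vanishes in tame cohomology if and only if a power of $\omega$ kills it. For projective $X$ the tame topology disappears from the statement. For instance, the kernel of the cycle map $\mathrm{CH}^n(X)/p^m\to H^n_\et(X,\nu(n))$ consists exactly of the cycles killed by a power of $\omega$.
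\end{remark}

We deduce Theorem \ref{thm:main} from a statement about arbitrary coefficients over any perfect field. Let $A$ be an abelian variety over $k$ and let $P\in A(k)$ have order $p^m$. The complex of Nisnevich sheaves with transfers
\[
L_P=[A\to A/\langle P\rangle],
\]
placed in degrees $0$ and $1$, has a natural $\Lambda$-linear model (Definition \ref{def:L}). The point $P$ gives a \emph{Bott map} $\tau_P:\Lambda\to L_P$. Let $T$ be the colimit of the tensor products $L_{P_1}\otimes\dots\otimes L_{P_N}$ along the Bott maps, repetitions being allowed.

\begin{theorem}\label{thm:motives}
Let $k$ be a perfect field of characteristic $p$.
\begin{enumerate}
\item For every complex $\cG$ of Nisnevich sheaves of $\Lambda$-modules with transfers and every smooth $X$ we have $H^i_t(X,\cG)\cong H^i_\Nis(X,T\otimes\cG)$.
\item The category $\DM_t(k,\Lambda)$ is the full subcategory of those $M\in\DM(k,\Lambda)$ for which all maps $\tau_P\otimes M$ are invertible. The localization functor is $T\otimes-$. The same holds for effective motives.
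\item If $k$ is algebraic over $\F_p$, both statements hold with a single pair $(A,P)$, which is defined over $\F_p$ and depends only on $p^m$.
\end{enumerate}
\end{theorem}

\begin{proof}[Sketch of the proof]
\begin{enumerate}
\item Let $H$ be a linear subspace of a field extension $F$ of an infinite field. We show that if $H$ contains $f$ or $1/f$ for every $f\in F^\times$, then $H$ contains a valuation ring of $F$ (Theorem \ref{thm:valuation}).
\item We apply this to the Artin-Schreier values in $F$. It follows that, up to Nisnevich coverings, coverings of degree prime to $p$ and extensions of $k$, the tame topology is generated in all dimensions by the coverings
\[
U_c=\{x^p-x=t\}\sqcup\{y^p-y=c/t\}\longrightarrow\Gm,\qquad c\in\bar k^\times.
\]
Over $\bar\F_p$ a counting argument shows that one value of $c$ suffices (Theorem \ref{thm:generators}).
\item The fibre powers of $U_c$ only involve rational curves and the Artin-Mumford curve $(x^p-x)(y^p-y)=c$. We choose $(A,P)$ such that all \'etale $\Lambda$-torsors on the complete curve are induced by the isogeny $A\to A/\langle P\rangle$. A transfer argument then shows that $\tau_P$ kills the augmented \v{C}ech complex of $U_c$ (Proposition \ref{prop:null}). This gives Theorem \ref{thm:motives}.
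\item We map $A$ to the Jacobian of a curve $C$, so that $P$ becomes a form $\omega$. Multiplication by $\omega$ factors through $\tau_P$, and it is injective on tame cohomology (Proposition \ref{prop:injective}). This gives Theorem \ref{thm:main}.\qedhere
\end{enumerate}
\end{proof}

The $K$-theoretic half of Theorem \ref{thm:classical} takes the following form.

\begin{corollary}\label{cor:K}
In the situation of Theorem \ref{thm:main} there is a class $\beta\in K_1(C;\Lambda)$ such that, for $X$ smooth and projective, the cyclotomic trace induces an isomorphism
\[
\colim_N K_{j+N}(X\times C^N;\Lambda)\cong\colim_N\TC_{j+N}(X\times C^N;\Lambda).
\]
The transition maps are the products with $\beta$, and those on the right are injective.
\end{corollary}

As in Thomason's work, Bott inversion implies purity.

\begin{corollary}\label{cor:purity}
Let $k$ be a perfect field of characteristic $p$. The groups $H^i_t(-,\nu(n))$ are homotopy invariant on smooth $k$-schemes. For a closed immersion $i:Z\to X$ of smooth $k$-schemes of pure codimension $r$ there is an isomorphism
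\[
Ri^!\nu_X(n)\cong\nu_Z(n-r)[-r]\quad\text{in }D((Z/k)_t).
\]
Moreover $\DM^\eff_t(k,\Lambda)\to\DM_t(k,\Lambda)$ is fully faithful.
\end{corollary}

\begin{remark}
The first two assertions of Corollary \ref{cor:purity} are the theorems of Merici and Koubaa without their hypothesis. Resolution of singularities in positive characteristic has recently been announced, see \cite[Theorem 1 and Remark 2]{PS26}. We do not use it, and to our knowledge Theorems \ref{thm:main} and \ref{thm:motives} are new even if one grants it. We do not know whether the curve in Theorem \ref{thm:main} can be taken to be elliptic for all $p^m$.
\end{remark}

\section{Tame sheaves with transfers}

\subsection{Generalities about the tame site}
We write $\Sm_k$ for the category of smooth quasi-projective $k$-schemes. Statements about other smooth varieties follow by Zariski descent.

An \'etale covering $\{U_i\to X\}$ is \emph{tame} if for every $x\in X$ and every valuation $v$ of $k(x)$ trivial on $k$ there are a point $u$ of some $U_i$ above $x$ and a tamely ramified extension of $v$ to $k(u)$. Nisnevich coverings are tame, and so are finite \'etale coverings of proper schemes. We use the following facts from \cite[\S\S2--4]{HS21}. Tame coverings have finite subcoverings. Tame cohomology commutes with filtered colimits of sheaves and with limits of schemes along affine maps. It is invariant under universal homeomorphisms, and direct images along finite morphisms are exact.

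For a complex of presheaves $\cG$, we denote by $H^i_t(X,\cG)$ the hypercohomology of its tame sheafification. Complexes may be unbounded, and derived categories are regarded as $\infty$-categories. The next lemma is standard, compare \cite[\S2]{CM21}.

\begin{lemma}\label{lem:hyper}
Let $\cG$ be a complex of presheaves of $\Lambda$-modules on $\Sm_k$ which satisfies \v{C}ech descent for tame coverings. Then $H^i(\cG(X))=H^i_t(X,\cG)$ for all $X$.
\end{lemma}
\begin{proof}
We work on the small site of $X$. The functor $\cF\mapsto R\Gamma_t(-,\cF)$ embeds the derived category of tame sheaves fully faithfully into the category of complexes with \v{C}ech descent. We have to show that it is essentially surjective. The cohomological dimension of the objects of the site is bounded (Corollary \ref{cor:cd}), and cohomology commutes with filtered colimits. Hence the functor commutes with direct sums, and its image is a localizing subcategory. The image contains all bounded below complexes with descent. In particular it contains the \v{C}ech sheafifications of the free presheaves $\Lambda[V]$ on the objects $V$ of the site, and these generate.
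\end{proof}

\subsection{Transfers}
Let $\cD$ be the derived category of Nisnevich sheaves of $\Lambda$-modules with transfers on $\Sm_k$ \cite{MVW06,CD09}. It is closed symmetric monoidal and is compactly generated by the sheaves $\Lambda_\tr(X)$. We have
\[
\Lambda_\tr(X)\otimes\Lambda_\tr(Y)=\Lambda_\tr(X\times Y),\qquad \Hom(\Lambda_\tr(X),\cG[i])=H^i_\Nis(X,\cG).
\]

\begin{notation}
Let $\cA\subset\cD$ be the subcategory of complexes whose tame sheafification is acyclic. For an \'etale morphism $U\to X$ we write $U^a$ for the $a$-th fibre power over $X$, and
\[
\Phi_U=[\cdots\to\Lambda_\tr(U^2)\to\Lambda_\tr(U)\to\Lambda_\tr(X)]
\]
for the augmented \v{C}ech complex, with last term in degree $0$.
\end{notation}

A complex $\cG\in\cD$ satisfies descent for $U\to X$ if and only if $\Hom(\Phi_U,\cG[i])=0$ for all $i$. If $U\to X$ is a tame covering, then $\Phi_U\in\cA$. Indeed, tame coverings split over finite algebras over a tame henselization, so the proof of \cite[Proposition 6.12]{MVW06} applies; see also \cite[\S16]{HS21}.

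The quotient $\cD/\cA$ is the derived category of tame sheaves with transfers. Accordingly, the categories $\DM_t^\eff(k,\Lambda)$ and $\DM_t(k,\Lambda)$ of \cite[\S2]{Mer24} are the quotients of $\DM^\eff(k,\Lambda)$ and $\DM(k,\Lambda)$ by the localizing tensor ideals generated by the image of $\cA$.

\section{Generators for the tame topology}

\subsection{Additive subgroups and valuation rings}
In this subsection $k$ denotes an arbitrary infinite field.

\begin{theorem}\label{thm:valuation}
Let $F/k$ be a field extension and let $H\subset F$ be a $k$-linear subspace. Assume that $f\in H$ or $f^{-1}\in H$ for every $f\in F^\times$. Then there is a valuation ring $\cO$ of $F$ with $k\subset\cO\subset H$.
\end{theorem}

This is an additive counterpart of the constructions of valuations from multiplicative subgroups in \cite{AEJ87} and \cite{BT02}. For the relation between Artin-Schreier values and a given valuation, see \cite{CP15}. Our proof transports the hypothesis to the Kronecker function ring of $F/k$, a classical construction of Krull which we now recall.

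Let $F[z]$ be the polynomial ring in infinitely many variables $z_1,z_2,\dots$, and let $F(z)$ be its fraction field. For $f\in F[z]$ let $\co f\subset F$ be the $k$-span of the coefficients of $f$. For subspaces $V,W\subset F$ let $VW$ be the span of the products. If $f$ and $g$ have no variable in common, then $\co{fg}=\co f\co g$.

A valuation $v$ of $F$ trivial on $k$ extends to $F(z)$ by taking for $|f|_v$ the largest value of a coefficient of $f$. Put
\[
B=\{\xi\in F(z)\mid |\xi|_v\leq1\text{ for all such }v\}.
\]
If $z_i$ occurs neither in $\xi$ nor in $\eta$, then $|\xi+z_i\eta|_v=\max(|\xi|_v,|\eta|_v)$ for all $v$, and therefore $\xi B+\eta B=(\xi+z_i\eta)B$. So $B$ is a B\'ezout domain with fraction field $F(z)$. In particular its localizations at prime ideals are valuation rings.

\begin{lemma}\label{lem:content}
Let $f,g\in F[z]$ be non-zero with $f/g\in B$. Then there is a non-zero finite dimensional subspace $V\subset F$ such that $\co fV\subset\co gV$.
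\end{lemma}
\begin{proof}
Put $W=\co g$ and let $a\neq0$ be a coefficient of $f$. If $W/a$ generated a proper ideal of $k[W/a]$, there would be a valuation with $|w|_v<|a|_v$ for all $w\in W$. This is excluded by $f/g\in B$. Hence $a^d\in W(W+ka)^{d-1}$ for some $d\geq1$, and $V_a=(W+ka)^{d-1}$ satisfies $aV_a\subset WV_a$. Let $V$ be the product of the $V_a$.
\end{proof}

Let $\cH$ be the set of those $\xi\in F(z)$, say in the variables $z_1,\dots,z_n$, for which $\xi(s)$ is defined and lies in $H$ for all $s$ in a non-empty Zariski open subset of $k^n$. It is a $k(z)$-linear subspace of $F(z)$, it is stable under permutations of the variables, and $\cH\cap F=H$.

\begin{lemma}\label{lem:count}
Let $\alpha,\gamma\in F[z_1,\dots,z_n]$ be non-zero. Then $\co\alpha/\gamma\subset\cH$ or $\co\gamma/\alpha\subset\cH$.
\end{lemma}
\begin{proof}
Otherwise both of the sets
\begin{align*}
S&=\{s\in k^n\mid \gamma(s)\neq0,\ \co\alpha\not\subset\gamma(s)H\},\\
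S'&=\{u\in k^n\mid \alpha(u)\neq0,\ \co\gamma\not\subset\alpha(u)H\}
\end{align*}
are Zariski dense. Put $d=\dim\co\alpha$, $e=\dim\co\gamma$ and $N=d+e$. Since $k$ is infinite, the preimage of a proper subspace under $\alpha:k^n\to\co\alpha$ is a proper closed subset, and $k^n$ is irreducible. We can therefore choose $u_1,\dots,u_N\in S'$, one after the other, such that any $d$ of the $\alpha(u_i)$ are linearly independent. In the same way we choose $s_1,\dots,s_N\in S$ such that any $e$ of the $\gamma(s_j)$ are linearly independent.

For fixed $j$, the proper subspace $\co\alpha\cap\gamma(s_j)H$ of $\co\alpha$ contains at most $d-1$ of the $\alpha(u_i)$. So $\alpha(u_i)/\gamma(s_j)$ lies in $H$ for at most $N(d-1)$ pairs $(i,j)$. Likewise its inverse lies in $H$ for at most $N(e-1)$ pairs. As $N(d+e-2)<N^2$, this contradicts the hypothesis on $H$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
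Let $\xi,\xi'\in F(z)$ with $\xi\xi'\in B$. Then $\xi\in\cH$ or $\xi'\in\cH$.
\end{lemma}
\begin{proof}
We may assume that $\xi=f/g$ and $\xi'=f'/g'$ are non-zero. Renaming the variables of $\xi'$ affects neither its values $|\xi'|_v$ nor its membership in $\cH$. So we may assume that $f,g$ have no variable in common with $f',g'$. By Lemma \ref{lem:content} there is a $V$ with
\[
\co f\co{f'}V\subset\co g\co{g'}V.
\]
Choose linear forms $l,l'$ in new variables with $\co l=\co fV$ and $\co{l'}=\co{g'}V$. Put $\alpha=g'l$ and $\gamma=gl'$. Then
\[
\xi=fl'/\gamma,\quad \co{fl'}=\co\alpha,\qquad \xi'=f'l/\alpha,\quad\co{f'l}\subset\co\gamma.
\]
Thus $\xi$ lies in the $k(z)$-span of $\co\alpha/\gamma$, and $\xi'$ in that of $\co\gamma/\alpha$. We conclude by Lemma \ref{lem:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:valuation}]
Consider the $B$-module $I=\{\xi\in F(z)\mid\xi B\subset\cH\}$. By Lemma \ref{lem:dichotomy} it contains $\xi$ or $\xi^{-1}$ for every $\xi\neq0$. In particular $B\subset I$. Let
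\[
\Sigma=\{x\in B\setminus\{0\}\mid x^{-1}\notin I\}.
\]
It is enough to find a prime ideal $\fp\supset\Sigma$ of $B$. Then $B_\fp\subset I\subset\cH$, and we can take $\cO=B_\fp\cap F$. We may assume that $\Sigma$ is not empty.

Two elements $x,y\in\Sigma$ never generate the unit ideal. Indeed, by symmetry we may assume $y/x\in I$, and then $ax+by=1$ would give $x^{-1}=a+by/x\in I$.

For $x\in\Sigma$ the ideal $\{b\in B\mid b/x\in I\}$ is proper and contains $x$. Choose a maximal ideal $\fm_x$ containing it. The radical of $x$ in the valuation ring $B_{\fm_x}$ is prime. Let $\fp_x$ be its intersection with $B$. If $y\in\fp_x$ is non-zero, then $sy^N=bx$ for some $N$, some $b\in B$ and some $s\in B\setminus\fm_x$. Since $b/y^N=s/x$ is not in $I$, we get $y^N\in\Sigma$.

So every non-zero element of $\fp_x$ has a power in $\Sigma$. It follows that $\fp_x+\fp_{x'}\neq B$ for all $x,x'\in\Sigma$. Two primes of $B$ inside a common maximal ideal are comparable. Hence the $\fp_x$ form a chain, and their union is a prime ideal containing $\Sigma$.
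\end{proof}

Over $\bar\F_p$ the linearity assumption can be dropped. This is the reason why a single Bott element suffices over finite fields.

\begin{corollary}\label{cor:additive}
Let $k$ be algebraically closed, let $F/k$ be a field extension and let $H_0\subset F$ be an additive subgroup. For $c\in k^\times$ consider the condition
\begin{equation}\label{eq:condition}
f\in H_0\quad\text{or}\quad c/f\in H_0\qquad\text{for every }f\in F^\times.
\end{equation}
Assume that \eqref{eq:condition} holds for all $c$, or that $k=\bar\F_p$ and it holds for one $c$. Then $H_0$ contains a valuation ring $\cO\supset k$ of $F$.
\end{corollary}
\begin{proof}
We check that $H=\{f\in F\mid kf\subset H_0\}$ satisfies the hypothesis of Theorem \ref{thm:valuation}. Suppose that $af\notin H_0$ and $b/f\notin H_0$ with $a,b\in k$. In the first case this contradicts \eqref{eq:condition} for $c=ab$.

In the second case choose a finite field $\F_q$ containing $a$, $b$ and $c$. The sets $\{\lambda\in\F_q\mid\lambda f\in H_0\}$ and $\{\lambda\in\F_q\mid\lambda c/f\in H_0\}$ are proper subgroups of $\F_q$. Each has at most $q/2-1$ non-zero elements. So there is a $\lambda\in\F_q^\times$ with $\lambda f\notin H_0$ and $c/(\lambda f)\notin H_0$, again a contradiction.
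\end{proof}

\subsection{Elementary coverings}
We return to our perfect field $k$ and write $\wp(x)=x^p-x$. For every $c\in\bar k^\times$ choose a finite extension $k_c\subset\bar k$ of $k$ containing $c$, and consider
\[
U_c=\{\wp(x)=t\}\sqcup\{\wp(y)=c/t\}\longrightarrow\Spec k_c[t^{\pm1}].
\]
This is a tame covering: the first component is unramified at the valuations with $|t|\leq1$, and the second at those with $|t|\geq1$. It plays the role of the Laurent coverings in Tate's acyclicity theorem.

\begin{definition}\label{def:elementary}
The \emph{elementary coverings} of $X\in\Sm_k$ are
\begin{enumerate}
\item[(a)] the Nisnevich coverings,
\item[(b)] the finite \'etale morphisms of constant degree prime to $p$,
\item[(c)] the morphisms $X_{k'}\to X$ with $k'/k$ finite Galois,
\item[(d)] the pullbacks of the $U_c$ along $k$-morphisms $X\to\Spec k_c[t^{\pm1}]$.
\end{enumerate}
If $k$ is algebraic over $\F_p$, we fix one $c$ and only allow this value in (d).
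\end{definition}

Kerz and Schmidt \cite{KS10} showed that the tameness of a finite covering can be tested on curves. The following theorem does the same for tame descent.

\begin{theorem}\label{thm:generators}
Every tame covering in $\Sm_k$ is a covering for the topology generated by the elementary coverings. A complex of presheaves which satisfies \v{C}ech descent for elementary coverings therefore satisfies \v{C}ech descent for all tame coverings.
\end{theorem}
\begin{proof}
Elementary coverings are stable under pullback, so the second assertion follows from the first by \cite[Corollary C.2]{Hoy14}.

Let $U\to X$ be a tame covering. Endow the \'etale $X$-schemes of finite type with the topology generated by the elementary coverings. By Deligne's theorem \cite[VI, 9.0]{SGA4} this site has enough points. A point is represented by a cofiltered limit $\Spec R$ of affine \'etale $X$-schemes over which every elementary covering has a section, compare \cite{GK15}. We have to lift $\Spec R\to X$ to $U$.

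By (a), the ring $R$ is local and henselian. Its residue field $F$ is separable algebraic over $k(x)$ for some $x\in X$. By (b), the absolute Galois group $G_F$ has no proper open subgroup of index prime to $p$, so it is a pro-$p$ group. By (c) we can choose a $k$-embedding $\bar k\to R$. By (d), the subgroup $H_0=\wp(F)$ satisfies the hypothesis of Corollary \ref{cor:additive} over $\bar k$. We obtain a valuation ring $\cO$ of $F$ with
\[
\bar k\subset\cO\subset\wp(F).
\]

Extend its valuation to a valuation $w$ of $F^{\mathrm{sep}}$. We claim that the inertia group of $w$ is all of $G_F$. Otherwise it is contained in a normal subgroup of index $p$. The integral closure of $\cO$ in the corresponding extension is then a non-trivial \'etale $\Z/p$-torsor. But $H^1_\et(\cO,\Z/p)=\cO/\wp(\cO)$ maps to zero in $F/\wp(F)$, which proves the claim. As $G_F$ is a pro-$p$ group, it is contained in the wild inertia group of $w$ over $k(x)$.

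Since $U\to X$ is tame, there are a point $u\in U$ above $x$ and a tamely ramified extension $w'$ of $w|_{k(x)}$ to $k(u)$. Choose a $k(x)$-embedding $k(u)\to F^{\mathrm{sep}}$ under which $w$ restricts to $w'$. Its image is fixed by the wild inertia group, so it lies in $F$. The resulting $F$-point of $U$ lifts to $R$ by Hensel's lemma.
\end{proof}

\section{Bott elements attached to abelian varieties}

\subsection{\texorpdfstring{Visible classes and definition of $L_P$}{Visible classes and definition of L}}
We borrow the notion of visibility from \cite{CrM00}.

\begin{definition}
A \emph{Bott pair} over $k$ is an abelian variety $A$ with a point $P\in A(k)$ of order exactly $p^m$. We regard $P$ as an embedding $\Lambda\to A$. For a $k$-scheme $X$, a class in $H^1_\et(X,\Lambda)$ is \emph{$P$-visible} if its image in $H^1_\et(X,A)$ vanishes. Equivalently, it is the pullback of the torsor $A\to A/\langle P\rangle$ along a morphism from $X$.
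\end{definition}

Bott pairs exist over $\F_p$: take the Weil restriction of an ordinary elliptic curve over a sufficiently large finite field. If there is a homomorphism $(A,P)\to(A',P')$, then $P$-visible classes are $P'$-visible.

\begin{lemma}\label{lem:visible}
\begin{enumerate}
\item Any two Bott pairs admit homomorphisms to a third one.
\item Let $Z$ be a smooth projective $k$-scheme of dimension at most $1$. Every class $\chi\in H^1_\et(Z,\Lambda)$ is visible for some Bott pair over $k$.
\item If $k$ is algebraic over $\F_p$ and $\dim Z=0$, every class is visible for every Bott pair.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), divide $A\times A'$ by $(P,-P')$. Part (3) is Lang's theorem $H^1_\et(Z,A)=0$.

In (2) we may replace $k$ by a finite extension $k'$. Indeed, if $\chi_{k'}$ is visible for a pair $(A,P)$ over $k'$, then $\chi$ is visible for $(R_{k'/k}A,P)$, because $H^1_\et(Z,R_{k'/k}A)=H^1_\et(Z_{k'},A)$. By (1) we may then assume that $Z$ is geometrically connected. If $Z$ is a point, we may assume $\chi=0$. If $Z$ is a curve with Jacobian $J$, we may assume that $\chi$ is pulled back from an extension $0\to\Lambda\to J'\to J\to0$ \cite[Chapter VI]{Ser59}. Choose any Bott pair $(A_0,P_0)$ and let $A$ be the pushout of $J'\leftarrow\Lambda\to A_0$. It is an extension of $J$ by $A_0$, hence an abelian variety. The class $\chi$ vanishes in $H^1_\et(Z,J')$, and so in $H^1_\et(Z,A)$.
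\end{proof}

Smooth commutative algebraic groups are \'etale sheaves with transfers \cite[Lemme 3.1.2]{Org04}, and their \'etale cohomology presheaves have transfers \cite[Lemma 6.21]{MVW06}. So the following definition yields complexes of presheaves of $\Lambda$-modules with transfers.

\begin{definition}\label{def:L}
Let $\cW=[W_m\cO\xrightarrow{F-1}W_m\cO]$ be the Artin-Schreier-Witt complex, in degrees $0$ and $1$. For a Bott pair $(A,P)$ let $L_P\subset\cW$ be the subcomplex which has the same term in degree $0$, and in degree $1$ the Witt vectors whose class in $H^1_\et(-,\Lambda)$ is $P$-visible. The \emph{Bott map} is the inclusion $\tau_P:\Lambda\to L_P$.
\end{definition}

We use the same notation for the images in $\cD$. The Nisnevich cohomology sheaves of $L_P$ are $\Lambda$ in degree $0$ and
\[
\cQ_P=\mathrm{coker}(A\to A/\langle P\rangle)
\]
in degree $1$. Let $\epsilon$ be the morphism from the \'etale to the Nisnevich site. Then $L_P$ and $[A\to A/\langle P\rangle]$ are both the fibre of $R\epsilon_*\Lambda\to(R^1\epsilon_*\Lambda/\cQ_P)[-1]$, which gives the description in the introduction. Since $A\to A/\langle P\rangle$ is a tame covering, the cone $\cQ_P[-1]$ of $\tau_P$ lies in $\cA$.

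\subsection{\texorpdfstring{\v{C}ech complexes of elementary coverings}{Cech complexes of elementary coverings}}
We show that $\Phi_U$ is killed by a Bott map by exhibiting the latter as a transfer from $U$, in a derived sense. This is the principle of the inductors of \cite{Tho85}.

Let $G$ be a finite group, $\tilde X\to X$ a $G$-torsor in $\Sm_k$ and $S$ a finite $G$-set. Put $U=\tilde X\times^GS$. Let $\cC$ be the full subcategory of $\Lambda[G]$-modules formed by the finite direct sums of the modules $\Lambda[S^a]$, $a\geq0$. It is stable under tensor products and duals. The orbits of $G$ in $S^a\times S^b$ form a basis of $\Hom_G(\Lambda[S^a],\Lambda[S^b])$, and each orbit defines a finite correspondence from $U^a$ to $U^b$. This gives an additive functor $h$ from $\cC$ to presheaves with transfers, with $h(\Lambda[S^a])=\Lambda_\tr(U^a)$. The closed immersions $U^{a+b}\to U^a\times U^b$ give a natural transformation
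\[
\Delta:h(M\otimes M')\to h(M)\otimes h(M').
\]

Let $K$ be the tensor algebra on $\Lambda[S]$, with generators in degree $-1$ and differential determined by $ds=1$ for $s\in S$. Then $h(K)=\Phi_U$. If a subgroup of $G$ fixes an element $\sigma\in\Lambda[S]$ with $d\sigma=1$, then left multiplication by $\sigma$ is a contraction of $K$ which is equivariant for this subgroup. Taking $\sigma=|S|^{-1}\sum_s s$ shows that $\Phi_U=0$ for coverings of type (b).

Let $K_2=[\Lambda[S^2]\to\Lambda[S]\to\Lambda]$ be the part of $K$ in degrees $\geq-2$. The dual of the inclusion $\Lambda\to K_2$ induces a map
\[
e_U:h(K_2^\vee)\to\Lambda_\tr(X)\to\Lambda.
\]

\begin{lemma}\label{lem:inductor}
If $\tau_P\circ e_U=0$, then the map $\tau_P\otimes\Phi_{U'}$ is zero for every pullback $U'\to X'$ of $U\to X$.
\end{lemma}
\begin{proof}
The map $e_{U'}$ factors through $e_U$, so we may assume $U'=U$. The multiplication $K_2\otimes K\to K$ is adjoint to a map $K\to K_2^\vee\otimes K$, which is a section of $K_2^\vee\otimes K\to K$. Therefore the composition
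\[
\Phi_U\to h(K_2^\vee\otimes K)\xrightarrow{\Delta}h(K_2^\vee)\otimes\Phi_U\xrightarrow{e_U\otimes1}\Phi_U
\]
is the identity. Composing with $\tau_P\otimes\Phi_U$ gives the claim.
\end{proof}

Let $Y_c$ be the smooth projective model over $\bar k$ of the curve $\wp(x)\wp(y)=c$.

\begin{proposition}\label{prop:null}
\begin{enumerate}
\item Let $U\to X$ be $\Spec k'\to\Spec k$ for a finite Galois extension $k'/k$. Then $\tau_P\circ e_U=0$ for some Bott pair. If $k$ is algebraic over $\F_p$, this holds for every Bott pair.
\item Let $(A,P)$ be a Bott pair for which all classes in $H^1_\et(Y_c,\Lambda)$ are visible. If $k_c$ is large enough, then $\tau_P\circ e_{U_c}=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases $X$ is affine. We regard $M\in\cC$ as a local system on $X$ and put
\[
\cL(M)=\Hom(h(M^\vee),L_P)\ \subset\ \cE(M)=\Hom(h(M^\vee),\cW)=\Gamma(X,M\otimes\cW),
\]
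where $\Hom$ is taken termwise in presheaves with transfers. These are two-term complexes of additive functors on $\cC$, and $\cE(M)$ computes $R\Gamma_\et(X,M)$. We evaluate them on bounded complexes by totalization. The map $\tau_P\circ e_U$ is null-homotopic if and only if the image of $1\in H^0(\cL(\Lambda))$ in $H^0(\cL(K_2))$ is zero.

(1) The complex $K_2$ has cohomology only in degree $-2$, and $k$ has $p$-cohomological dimension at most $1$. Hence $H^0(\cE(K_2))=0$. By Lemma \ref{lem:visible}, the complex $\cE(K_2)$ is the directed union of the $\cL(K_2)$ for varying $P$. If $k$ is algebraic over $\F_p$, it is equal to each of them.

(2) Here $G=(\Z/p)^2$, the torsor $\tilde X$ is given by $\wp(x)=t$, $\wp(y)=c/t$, and $S$ has two orbits. We pass to the colimit over all choices of $k_c$, and so assume that $X=\Gm$ over $\bar k$. Let $j:X\to\mathbb{P}^1_{\bar k}$ be the inclusion. Using functorial resolutions, put
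\[
\cM(M)=R\Gamma_\et(\mathbb{P}^1_{\bar k},j_*M).
\]
Restriction to $X$ gives a map $\cM\to\cE$ in the derived category of additive functors on $\cC$.

We claim that it factors through $\cL$. The complex $\cM(\Lambda[S^a])$ computes the cohomology with coefficients in $\Lambda$ of the smooth compactification of $U^a$. This is a disjoint union of copies of $\mathbb{P}^1$ and $Y_c$. Hence $\cM$ has cohomology in degrees $0$ and $1$ only, and all classes in $H^1(\cM)$ are visible. As $\cE/\cL$ is concentrated in degree $1$, the map $\cM\to\cE/\cL$ is determined by its effect on $H^1$. This is zero, and the claim follows.

The class $1$ comes from $H^0(\cM(\Lambda))$, so it remains to show that $H^0(\cM(K_2))=0$. At every point of $\mathbb{P}^1$ one of the two components of $U_c$ is unramified. The inertia group $I$ at that point therefore fixes an element of $S$, and the stalk $K^I$ of $j_*K$ is contractible. Thus $j_*K_2$ has a single cohomology sheaf, in degree $-2$. Since $\mathbb{P}^1_{\bar k}$ has $p$-cohomological dimension $1$ \cite[X, 5.2]{SGA4}, we get $H^0(\mathbb{P}^1_{\bar k},j_*K_2)=0$.
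\end{proof}

The group $H^1_\et(Y_c,\Lambda)$ is finite, and its elements are defined over a finite extension of $k$. By Lemma \ref{lem:visible}, pairs as in (2) exist. For $c=1$ they exist over $\F_p$.

\begin{example}\label{ex:two}
Let $p^m=2$. Then $Y_c$ is the \'etale double covering of the elliptic curve $w^2+tw=t^3+ct$, where $w=t(x+y)$. The latter has $j$-invariant $c^{-2}$. So every ordinary elliptic curve over $\bar\F_2$ is isomorphic to some $Y_c$. If $E$ is such a curve and $P$ is its point of order $2$, choose $c$ with $Y_c\cong E/\langle P\rangle$. The only non-zero class in $H^1_\et(Y_c,\Z/2)$ is that of $E\to Y_c$, and it is $P$-visible.
\end{example}

\section{Bott inversion and purity in positive characteristic}

\subsection{Bott inversion for complexes with transfers}
Call a set $\cS$ of Bott pairs \emph{sufficient} if, for suitable choices in Definition \ref{def:elementary}, every elementary covering $U\to X$ of type (c) or (d) satisfies $\tau_P\otimes\Phi_U=0$ for some $(A,P)\in\cS$. By Lemma \ref{lem:inductor} and Proposition \ref{prop:null}, the following sets are sufficient:
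\begin{itemize}
\item the set of all isomorphism classes of Bott pairs;
\item if $k$ is algebraic over $\F_p$, any single pair for which $H^1_\et(Y_c,\Lambda)$ is visible for one $c$.
\end{itemize}

Fix a sufficient set $\cS$. Define $T\in\cD$ as the filtered colimit of the tensor products $L_{P_1}\otimes\dots\otimes L_{P_N}$, indexed by the finite subsets of $\cS\times\mathbb{N}$, along the Bott maps. Let $\cN$ be the cone of $\Lambda\to T$.

\begin{proposition}\label{prop:ideal}
The subcategory $\cA$ is a tensor ideal of $\cD$. It contains $\cN$, and $T\otimes\cG=0$ for all $\cG\in\cA$.
\end{proposition}
\begin{proof}
Let $\cA'$ be the localizing subcategory generated by the $\Phi_U$ for the elementary coverings of type (c) and (d). These coverings are tame, so $\cA'\subset\cA$. It is a tensor ideal because $\Phi_U\otimes\Lambda_\tr(Z)=\Phi_{U\times Z}$.

We claim that $\cA'=\cA$. Any $\cG\in\cA$ fits into a triangle $\cG'\to\cG\to\cG''$ with $\cG'\in\cA'$ and $\cG''$ right orthogonal to $\cA'$. The complex $R\Gamma_\Nis(-,\cG'')$ satisfies descent for all elementary coverings. For type (a) this is clear, for type (b) we have $\Phi_U=0$, and for types (c) and (d) it is the orthogonality. Theorem \ref{thm:generators} and Lemma \ref{lem:hyper} give
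\[
H^i_\Nis(X,\cG'')=H^i_t(X,\cG'')
\]
for all $X$. The right hand side vanishes, as $\cG''\in\cA$. Hence $\cG''=0$, which proves the claim.

Let $\Phi_U$ be one of the generators of $\cA'$. Since $\cS$ is sufficient, every term of the filtered system defining $T\otimes\Phi_U$ maps to some later term by the zero map. So $T\otimes\Phi_U=0$, and $T$ kills all of $\cA$. Finally $\cN$ is a filtered colimit of iterated extensions of objects of the form $\cQ_P[-1]\otimes\cG$, and these lie in the ideal $\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motives}]
We prove (1) and (2) for any sufficient set $\cS$, which also gives (3).

Let $\cG\in\cD$. The cone $\cN\otimes\cG$ of $\cG\to T\otimes\cG$ lies in $\cA$. Since $\cN\otimes T=0$, the map $T\otimes\cG\to T\otimes T\otimes\cG$ is an isomorphism. If $\cG'\in\cA$, the composition of any map $\cG'\to T\otimes\cG$ with this isomorphism factors through $T\otimes\cG'=0$. So $T\otimes\cG$ is right orthogonal to $\cA$, and $T\otimes-$ is the localization functor with kernel $\cA$.

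In particular $T\otimes\cG$ satisfies descent for all tame coverings. By Lemma \ref{lem:hyper},
\[
H^i_\Nis(X,T\otimes\cG)=H^i_t(X,T\otimes\cG)=H^i_t(X,\cG).
\]
If all $\tau_P\otimes\cG$ with $(A,P)\in\cS$ are invertible, then $\cG=T\otimes\cG$ is local. Conversely, $\tau_P$ is invertible on local objects because $\cQ_P\otimes T=0$.

The functors $\cD\to\DM^\eff(k,\Lambda)\to\DM(k,\Lambda)$ are monoidal and preserve colimits. The localizing tensor ideals generated by the image of $\cA$ therefore contain $\cN$ and are killed by $T$. So the same argument identifies the quotients by these ideals, and this is (2).
\end{proof}

\subsection{Bott inversion for the log de Rham-Witt sheaves}
By \cite{GL00} we have $\nu(n)=\Lambda(n)[n]$ in $\cD$. In particular the Zariski and Nisnevich cohomology groups of $\nu(n)$ agree and are homotopy invariant, and the wedge product comes from a map $\nu(n)\otimes\nu(n')\to\nu(n+n')$ in $\cD$.

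\begin{definition}\label{def:form}
A \emph{Bott form} over $k$ is a smooth projective geometrically connected curve $C$ with a section $\omega\in H^0(C,\nu(1))$ such that, for some $\chi\in H^1_\et(C,\Lambda)$, the product $\chi\cup\omega\in H^1_\et(C,\nu(1))$ is the class of a rational point. It is \emph{attached} to a Bott pair $(A,P)$ if the map
\[
\omega:\Lambda\to\uHom(\Lambda_\tr(C),\nu(1))
\]
in $\cD$ factors through $\tau_P$.
\end{definition}

\begin{lemma}\label{lem:form}
For every Bott pair $(A,P)$ there are a finite extension $k'/k$ and a Bott form over $k'$ which is attached to $(A,P)$ over every algebraic extension of $k'$.
\end{lemma}
\begin{proof}
We first work over $\bar k$. Regard $A$ as the Picard variety of its dual $A^\vee$. The line bundle $p^{m-1}P$ has order $p$, so it corresponds to a non-zero global logarithmic $1$-form on $A^\vee$. Choose a smooth projective connected curve $C$ with a morphism to $A^\vee$ along which this form has non-zero pullback. We obtain a homomorphism $A\to\Pic_C$. Let
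\[
\omega\in H^0(C,\nu(1))=\Pic(C)[p^m]
\]
be the image of $P$. Its reduction modulo $p$ is non-zero. Serre duality induces a perfect pairing between $H^1_\et(C,\Z/p)$ and the global logarithmic $1$-forms, and $H^1_\et(C,\Lambda)\to H^1_\et(C,\Z/p)$ is surjective. Hence there is a $\chi$ for which $\chi\cup\omega\in H^1_\et(C,\nu(1))=\Lambda$ is the class of a point. All these data are defined over some finite extension $k'$.

Now let the ground field be algebraic over $k'$, and work with integral coefficients. The composition $L_P\to R\epsilon_*\Lambda\to R\epsilon_*A$ is zero on the first cohomology sheaf, by the definition of $L_P$. So it lifts to a map $L_P\to A$, which restricts to $P$ on $\Lambda$. The complex $\uHom(\Z_\tr(C),\Gm)$ has the cohomology sheaves $\Gm$ and $\Pic_C$, and it is split by the rational point. The map $A\to\Pic_C$ respects transfers, as can be checked over algebraically closed fields, where transfers are sums of pullbacks. We obtain
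\[
L_P\to A\to\Pic_C\to\uHom(\Z_\tr(C),\Gm[1]).
\]
The functor forgetting the $\Lambda$-structure has the right adjoint $R\Hom_\Z(\Lambda,-)$, which sends $\Gm[1]$ to $\Gm/p^m=\nu(1)$. By adjunction we get a map $L_P\to\uHom(\Lambda_\tr(C),\nu(1))$ in $\cD$. Its composition with $\tau_P$ is $\pm\omega$.
\end{proof}

By Theorem \ref{thm:motives} there is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^i_\Zar(X,\nu(n))\to H^i_t(X,\nu(n))\to H^i_\Nis(X,\cN\otimes\nu(n))\to\cdots.
\end{equation}
A Bott form induces maps
\begin{equation}\label{eq:mult}
\cG\otimes\nu(n)\to\uHom(\Lambda_\tr(C),\cG\otimes\nu(n+1)),
\end{equation}
natural in $\cG\in\cD$. Applied to $\Lambda\to T\to\cN$, they give a map from the sequence \eqref{eq:les} for $(X,n)$ to the one for $(X\times C,n+1)$. On Zariski cohomology it is the external product with $\omega$. The same is true on tame cohomology, since $\nu(n)\to T\otimes\nu(n)$ is a tame local equivalence.

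\begin{proposition}\label{prop:nilpotent}
Assume that every pair in $\cS$ has an attached Bott form over $k$. Then every class in $H^i_\Nis(X,\cN\otimes\nu(n))$ is killed by an external product $\omega_1\cdots\omega_N$ of these forms.
\end{proposition}
\begin{proof}
We have $T\otimes\cN=0$, and $\Lambda_\tr(X)$ is compact. So the class is killed by some $\tau_{P_1}\otimes\dots\otimes\tau_{P_N}$. If $\omega_j$ is attached to $P_j$, the composition of the maps \eqref{eq:mult} for $\omega_1,\dots,\omega_N$ factors through $\tau_{P_1}\otimes\dots\otimes\tau_{P_N}\otimes\cN\otimes\nu(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a Bott pair over $\F_p$ for which $H^1_\et(Y_1,\Lambda)$ is visible. Lemma \ref{lem:form} provides a finite field $k_0$ and an attached Bott form $(C,\omega)$. Over any algebraic extension of $k_0$ this pair alone is sufficient. Take the colimit over $N$ of the sequences \eqref{eq:les} for $(X\times C^N,n+N)$. By Proposition \ref{prop:nilpotent}, applied to each $X\times C^N$, the third terms have colimit zero. This is the asserted isomorphism. The transition maps in tame cohomology are injective by Proposition \ref{prop:injective}.

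If $p^m=2$, we can start instead from the pair $(E,P)$ of Example \ref{ex:two} and take $C=E$ in Lemma \ref{lem:form}.
\end{proof}

\subsection{\texorpdfstring{$K$-theory and topological cyclic homology}{K-theory and topological cyclic homology}}

\begin{proof}[Proof of Corollary \ref{cor:K}]
On $\F_p$-schemes, the $p$-completions of $K$ and $\TC$ are algebras over $K(\F_p)^\wedge_p=H\Z_p$. So they remain ring spectra after passing to coefficients in $\Lambda$. By \cite{GL00} and \cite{GH99}, for smooth $V$ the Postnikov towers give convergent multiplicative spectral sequences
\[
H^i_\Zar(V,\nu(n))\Rightarrow K_{n-i}(V;\Lambda),\qquad H^i_\et(V,\nu(n))\Rightarrow\TC_{n-i}(V;\Lambda),
\]
and the cyclotomic trace induces the natural map between them. Since $\nu(2)=0$ on $C$, the form $\omega$ lifts to a class $\beta\in K_1(C;\Lambda)$.

Take $V=X\times C^N$. It is projective, so its \'etale and tame cohomology agree. In total degree $j+N$ only the terms with $0\leq i\leq\dim X-j$ can be non-zero, and this range does not depend on $N$. Hence the colimits of the spectral sequences along $\beta$ still converge. Their initial terms are isomorphic by Theorem \ref{thm:main}, and so are their abutments.

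Let $\chi$ and the rational point $x$ be as in Definition \ref{def:form}. The unit map sends $\chi$ to a class $\tilde\chi\in\TC_{-1}(C;\Lambda)$. The product $\tilde\chi\beta$ lies in the subgroup $H^1_\et(C,\nu(1))$ of $\TC_0(C;\Lambda)$, where it equals $\pm[\cO_x]$. The external product with $[\cO_x]$ is split by the direct image along $V\times C\to V$. So the product with $\beta$ is injective on $\TC$.
\end{proof}

\subsection{Purity for the tame topology}

\begin{proof}[Proof of Corollary \ref{cor:purity}]
\textbf{Step 1: Homotopy invariance.} Finite extensions of $k$ give tame coverings. By the Hochschild-Serre spectral sequence we may therefore assume that $k$ is algebraically closed. Let $\cS$ consist of all Bott pairs. By Lemma \ref{lem:form}, Proposition \ref{prop:nilpotent} applies.

Let $a\in H^i_t(X\times\mathbb{A}^1,\nu(n))$ be a class which vanishes on $X\times0$. By \eqref{eq:les}, some product $a\,\omega_1\cdots\omega_N$ comes from the Zariski cohomology of $X\times\mathbb{A}^1\times C_1\times\dots\times C_N$. It is then pulled back from $X\times C_1\times\dots\times C_N$. As it vanishes on the zero section, it is zero. Proposition \ref{prop:injective} gives $a=0$.

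\textbf{Step 2: Purity.} Let $k$ be perfect again. By Step 1 the complex $T\otimes\nu(n)\in\cD$ is $\mathbb{A}^1$-local. Hence
\[
H^i_t(X,\nu(n))=\Hom_{\DM^\eff}(M(X),T(n)[n+i]),
\]
and likewise for cohomology with support. The Gysin triangle \cite[Theorem 15.15]{MVW06} yields
\[
H^j_{t,Z}(X,\nu(n))=\Hom_{\DM^\eff}(M(Z)(r)[2r],T(n)[n+j]).
\]
If $n\geq r$, the cancellation theorem \cite{Voe10} identifies this group with $H^{j-r}_t(Z,\nu(n-r))$.

If $n<r$, we have to show that it vanishes. By cancellation it is enough to show $\Hom(M(V)(1),T[*])=0$ for all smooth $V$. This is a direct summand of $H^*_t(V\times\Gm,\Lambda)$. The $p$-th power map of $\Gm$ acts on it by multiplication by $p$, hence nilpotently. It also acts bijectively, being a universal homeomorphism. So the summand is zero.

These identifications are compatible with \'etale base change \cite{Deg12}. Sheafifying them and using that $i_*$ is exact, we find that $R^ji^!\nu_X(n)$ is zero for $j\neq r$ and is $\nu_Z(n-r)$ for $j=r$.

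\textbf{Step 3: Cancellation.} By Theorem \ref{thm:motives}, the functor $\DM_t^\eff(k,\Lambda)\to\DM_t(k,\Lambda)$ is the restriction of $\DM^\eff(k,\Lambda)\to\DM(k,\Lambda)$ to the objects of the form $T\otimes M$. The latter functor is fully faithful by \cite{Voe10}.
\end{proof}

\appendix
\section{Compactifications}

We used two properties of tame cohomology which follow from its description by compactifications. A compactification of $X$ is a dense open immersion $j:X\to\bar X$ into a reduced proper $k$-scheme, which may be singular.

\begin{proposition}[{\cite[Theorems 1 and 4]{MRS26}}]\label{prop:models}
Let $X\in\Sm_k$ and let $\cF$ be a tame sheaf of $\Lambda$-modules on $X$. There are \'etale sheaves of $\Lambda$-modules $\cF_{\bar X}$ on the compactifications of $X$ and an isomorphism
\[
H^i_t(X,\cF)\cong\colim_{\bar X}H^i_\et(\bar X,\cF_{\bar X}),
\]
natural in $X$ and $\cF$. If $\cF$ is an \'etale sheaf, then $\cF_{\bar X}=j_*\cF$.
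\end{proposition}

This also follows by combining \cite[\S14]{HS21}, \cite[Proposition 8.5]{Hub21} and \cite[Corollary 5.7]{Hub25}. Since $\bar X$ has $p$-cohomological dimension at most $\dim X+1$ \cite[X, 5.1]{SGA4}, we obtain:

\begin{corollary}\label{cor:cd}
In this situation $H^i_t(X,\cF)=0$ for $i>\dim X+1$.
\end{corollary}

\begin{proposition}\label{prop:injective}
Let $(C,\omega)$ be a Bott form over $k$ and let $X\in\Sm_k$. Then the external product
\[
\omega:H^i_t(X,\nu(n))\to H^i_t(X\times C,\nu(n+1))
\]
is injective.
\end{proposition}
\begin{proof}
Let $\pi:X\times C\to X$ be the projection. Represent an element of the kernel by a class $a\in H^i_\et(\bar X,j_*\nu(n))$. There is a compactification $j':X\times C\to\bar Z$ dominating $\bar X\times C$ such that $a\,\omega$ vanishes in $H^i_\et(\bar Z,j'_*\nu(n+1))$. By \cite[Th\'eor\`eme 5.2.2]{RG71} we may blow up $\bar X$ outside $X$, and replace $\bar Z$ by its strict transform, so that $\bar\pi:\bar Z\to\bar X$ becomes flat. Its fibres are then curves. By proper base change and \cite[X, 5.2]{SGA4}, the functors $R^q\bar\pi_*$ vanish on sheaves of $\Lambda$-modules for $q\geq2$.

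Let $\chi$ be as in Definition \ref{def:form}, and consider the composition
\[
j_*\nu(n)[-1]\xrightarrow{\chi\cup\omega}R\bar\pi_*j'_*\nu(n+1)\to j_*R^1\pi_*\nu(n+1)[-1]\to j_*\nu(n)[-1].
\]
The second map is the projection to the top cohomology sheaf, followed by restriction to $X$. The third is induced by the trace map of \cite[Chapter II]{Gro85}. The composition is an endomorphism of the sheaf $j_*\nu(n)$, so it is determined by its restriction to $X$. There it is the identity up to sign, because $\chi\cup\omega$ is the class of a rational point. The first map kills $a$. Hence $a=0$.
\end{proof}

\end{document}
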